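\documentclass{amsart}
\usepackage{geometry,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{oss}[teo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\ED}{\widetilde{E}}

\title{The many-particle Hardy inequality in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{26D10, 35P15, 81V27, 81V74}
\keywords{Hardy inequality, Poincar\'e inequality, fermions, anyons, thermodynamic limit.}

\begin{document}

\begin{abstract}
We prove that the best constant $\kappa_N$ in the Hardy inequality for $N$ fermions in the plane satisfies $1/\kappa_N=(\log N)/4+O(1)$. This settles a conjecture of Frank, Hoffmann-Ostenhof, Laptev and Solovej. The result holds for anyons of every non-bosonic statistics, with $4$ replaced by a multiple of the energy of the ideal anyon gas. We also show that this energy is independent of the boundary conditions and continuous in the statistics parameter.
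\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
For $N\ge2$ points $x_1,\dots,x_N\in\R^d$, we set
\[
W(x):=\sum_{1\le j<k\le N}\frac{1}{|x_j-x_k|^2}.
\]
The {\it many-particle Hardy inequality for fermions} asserts that
\begin{equation}\label{hardy}
\kappa_N\int_{\R^{dN}}W\,|u|^2\,dx\le\int_{\R^{dN}}|\nabla u|^2\,dx,\qquad\mbox{for every antisymmetric }u\in W^{1,2}(\R^{dN}).
\end{equation}
Here $\kappa_N$ is the best constant. It is the coupling beyond which $N$ fermions with an inverse-square attraction collapse.

M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof, Laptev and Tidblom proved in \cite{HHLT} that $\kappa_N\ge d^2/N$. For $d\ge3$, the true behaviour was found by Frank, T.~Hoffmann-Ostenhof, Laptev and Solovej \cite{FHLS}: the sequence $N^{1-2/d}\,\kappa_N$ has a positive and finite limit. The case $d=2$, to which we restrict from now on, is critical. The weight $W$ is not locally integrable, and without antisymmetry \eqref{hardy} fails for every positive constant. In this case it is conjectured in \cite{FHLS} that
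\begin{equation}\label{conj}
\lim_{N\to\infty}\kappa_N\,\log N=4.
\end{equation}
The upper bound comes from trial states, so the problem is the lower bound. The best one known to us is $\kappa_N\ge4/N$.

In the plane, fermions are one end of a family of statistics, that of {\it anyons}. For $0<\alpha\le1$ we set
\[
D_j:=-i\,\nabla_{x_j}+\alpha\,A_j,\qquad A_j(x):=\sum_{k\ne j}\frac{(x_j-x_k)^\perp}{|x_j-x_k|^2},\qquad (a,b)^\perp=(-b,a).
\]
Given an open set $\Omega\subset\R^2$, let $H_\alpha(\Omega^N)$ be the space of {\it symmetric} functions $\psi\in L^2(\Omega^N)$ which are locally $W^{1,2}$ away from the sets $\{x_j=x_k\}$ and satisfy
\[
T_\alpha(\psi):=\sum_{j=1}^N\int_{\Omega^N}|D_j\psi|^2\,dx<+\infty.
\]
We then define
\[
\kappa_N(\alpha):=\sup\left\{\kappa\ge0\,:\,\kappa\int_{\R^{2N}}W\,|\psi|^2\,dx\le T_\alpha(\psi)\ \mbox{ for every }\psi\in H_\alpha(\R^{2N})\right\}.
\]
In complex notation, multiplication by $\prod_{j<k}(x_j-x_k)/|x_j-x_k|$ turns $T_1$ into the Dirichlet integral on antisymmetric functions. Thus $\kappa_N(1)=\kappa_N$.

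Following a related estimate in \cite{HHLT}, Lundholm and Solovej \cite{LSo} proved that
\begin{equation}\label{popcorn}
\kappa_N(\alpha)\ge\frac4N\,\min\Big\{|(2p+1)\,\alpha-2q|^2\,:\,p,q\in\mathbb Z,\ 0\le p\le N-2\Big\}.
\end{equation}
This depends on the arithmetic of $\alpha$. For example, it is void for $\alpha=2/3$ and $N\ge3$. It raised the question whether the energy of the anyon gas is equally irregular. For $Q_0=(-1/2,1/2)^2$, the Neumann and Dirichlet energies are
\[
E_N:=\inf\Big\{T_\alpha(\psi)\,:\,\psi\in H_\alpha(Q_0^N),\ \|\psi\|_{L^2}=1\Big\}
\]
and $\ED_N$, the same infimum over functions with compact support in $Q_0^N$. Lundholm and Seiringer \cite{LSe} proved that, with two absolute constants $c_0,C_0>0$,
\begin{equation}\label{LS}
c_0\,\alpha\le\liminf_{N\to\infty}\frac{E_N}{N^2}\le\limsup_{N\to\infty}\frac{\ED_N}{N^2}\le C_0\,\alpha .
\end{equation}
To our knowledge, it has remained open whether the two middle terms agree, and whether they are continuous in $\alpha$.

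\subsection{Goal of the paper and main results}
We determine the behaviour of $\kappa_N(\alpha)$ for every $\alpha$. It is governed by
\[
\e(\alpha):=\inf_{N\ge1}\frac{\ED_N}{N^2}.
\]

\begin{teo}[Many-particle Hardy inequality]\label{teo:hardy}
Let $0<\alpha\le1$. Then $\e(\alpha)>0$ and there exists $C=C(\alpha)$ such that
\[
\left|\frac{1}{\kappa_N(\alpha)}-\frac{\pi}{2\,\e(\alpha)}\,\log N\right|\le C,\qquad\mbox{for every }N\ge2 .
\]
Moreover, $\e(1)=2\pi$. In particular, for fermions
\[
\frac1{\kappa_N}=\frac{\log N}{4}+O(1),
\]
and \eqref{conj} holds.
\end{teo}

\begin{oss}
Thus both the factor $1/N$ and the arithmetic factor in \eqref{popcorn} can be removed, at the price of a necessary logarithm. The theorem also allows one to cut off any $\psi\in H_\alpha(\R^{2N})$ near the sets $\{x_j=x_k\}$. Hence smooth functions supported away from these sets are dense, and $T_\alpha$ is the usual Friedrichs form.
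\end{oss}

Our second result identifies $\e(\alpha)$ with the energy of the gas and answers the two questions above.

\begin{teo}[The ideal anyon gas]\label{teo:gas}
Let $0<\alpha\le1$. There exists $C=C(\alpha)$ such that
\begin{equation}\label{gas}
\e(\alpha)\,N^2-C\,N^{11/6}\le E_N\le\ED_N\le\e(\alpha)\,N^2+C\,N^{15/8},\qquad\mbox{for every }N\ge1 .
\end{equation}
Moreover, $\alpha\mapsto\e(\alpha)$ is locally H\"older continuous on $(0,1]$, with every exponent smaller than $1/4$.
\end{teo}

\begin{oss}
By \eqref{LS}, the function $\e$ extends continuously to the bosonic value $\alpha=0$. We do not compute $\e(\alpha)$ for $0<\alpha<1$, nor do we claim that the exponents in Theorem \ref{teo:gas} are optimal.
\end{oss}

\subsection{Method of proof}
We follow the scheme by which Hayman \cite{Ha} bounded the first eigenvalue of a simply connected set in terms of its inradius. Bianchi and Brasco \cite{BB} showed that this scheme survives a change of the energy, by carrying it over to the fractional Laplacian. It has two parts:
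\begin{itemize}
\item[1.] a topological constraint gives a one-dimensional Poincar\'e inequality on each circle of a concentric family, and this is spread to a full neighbourhood;
\item[2.] the local inequalities are added by means of a covering, whose scale is dictated by the geometry.
\end{itemize}
For us, the circles are those described by two particles turning around their midpoint. A real antisymmetric function vanishes somewhere on each of them, exactly as in \cite{Ha,BB}. For anyons, the zero is replaced by a non-trivial phase. The resulting inequality on a circle goes back to \cite{LW,HHLT,LSo}.

Using these circles for all pairs at once costs a factor $N$, and the particles enclosed by a circle may cancel the phase. This explains both defects of \eqref{popcorn}. We use the circles only for pairs which have been isolated by the covering. To reach the sharp constant, three further points are needed.

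First, the covering depends on the configuration: it consists of the maximal dyadic squares containing at most $k$ particles. Stopping-time decompositions and local exclusion bounds are classical in this subject, see \cite{DL,Fe,LSo,LNP}. What matters here is that the configurations with a given covering form a product set, so that the local inequalities add up with no loss.

Second, we write $W$ as an average of dyadic sums, in the spirit of \cite{FL,GS}. An elementary entropy inequality then replaces the sum over all length scales by the integral $\int_1^N dk/k$.

Third, the lower bound involves $E_N$, while trial states involve $\ED_N$. The usual smooth localization does not compare the two, since a discarded particle leaves its magnetic flux among the remaining ones. We cover the boundary of a square by disks centered on it, and cut the state along circles which avoid all the particles. The region enclosed is simply connected, so the outer fluxes can be gauged away.

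\subsection{Plan of the paper}
Section \ref{sec:2} contains the notation and the covering lemma. The local inequalities are proved in Section \ref{sec:3}, and the boundary conditions are compared in Section \ref{sec:4}. Theorems \ref{teo:hardy} and \ref{teo:gas} are proved in Sections \ref{sec:5} and \ref{sec:6}. In Section \ref{sec:7} we derive a bound which is uniform in $\alpha$, and the Thomas--Fermi limit for trapped anyons. Appendix \ref{app} contains the averaging formula for $W$.

\section{Preliminaries}\label{sec:2}

\subsection{Notation}
Squares are open and may have any orientation. We write $T=T_\alpha$, $\e=\e(\alpha)$ and $E_0=\ED_0=0$. Note that $E_1=0$. For a configuration $x$ and a set $G\subset\R^2$, let $n_G=n_G(x)$ be the number of particles in $G$. When $\psi$ is fixed, we put
\[
\langle F\rangle:=\int F\,|\psi|^2\,dx .
\]
The letters $c_0,C_0$ denote positive absolute constants. The letter $C$, and the meaning of ``large'', may depend on a positive lower bound for $\alpha$ and on nothing else. Constants may change from line to line.

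By scaling, the energies of $n$ particles in a square $P$ are $E_n/|P|$ and $\ED_n/|P|$. The diamagnetic inequality $|\nabla_{x_j}|\psi||\le|D_j\psi|$ shows that $|\psi|\in W^{1,2}$, because the sets $\{x_j=x_k\}$ have codimension two. The Poincar\'e--Wirtinger inequality for $|\psi|$ then gives, for every $\Gamma\subset Q_0^n$ of positive measure,
\begin{equation}\label{wirt}
\int_{Q_0^n}|\psi|^2\,dx\le\frac{C_0}{|\Gamma|}\left(\int_\Gamma|\psi|^2\,dx+T(\psi)\right),\qquad\mbox{for every }\psi\in H_\alpha(Q_0^n).
\end{equation}

\subsection{Technical tools}
The first two lemmas are standard changes of gauge, see \cite{LSo,LSe}.

\begin{lemma}\label{lm:freeze}
Let $G\subset\Omega$ be open sets, with $G$ simply connected. Let $\psi\in H_\alpha(\Omega^N)$ and $1\le n\le N$. For almost every $y\in(\Omega\setminus G)^{N-n}$ there exists $\varphi\in H_\alpha(G^n)$ such that, on $G^n$,
\[
|\varphi|=|\psi(\cdot,y)|\qquad\mbox{and}\qquad|D_j\varphi|=|(D_j\psi)(\cdot,y)|,\quad\mbox{for }j=1,\dots,n .
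\]
\end{lemma}
\begin{proof}
The function $\Theta(z)=\sum_l\arg(z-y_l)$ has a smooth branch on $G$, and $\nabla\Theta(x_j)$ is the contribution of $y$ to $A_j$. We take $\varphi=\exp\big(i\alpha\sum_{j\le n}\Theta(x_j)\big)\,\psi(\cdot,y)$.
\end{proof}

\begin{lemma}\label{lm:glue}
Let $P_1,\dots,P_m$ be disjoint squares, $n_1+\dots+n_m=N$ and $\varepsilon>0$. There exists a normalized $\psi\in H_\alpha(\R^{2N})$, with compact support in $\{x:\,n_{P_l}(x)=n_l\mbox{ for all }l\}$, such that
\[
T(\psi)\le\sum_{l=1}^m\frac{\ED_{n_l}}{|P_l|}+\varepsilon .
\]
\end{lemma}
\begin{proof}
For $l<l'$, the set $P_l-P_{l'}$ is convex and does not contain the origin, so we can fix a branch of the argument on it. On $\prod_lP_l^{n_l}$, let $\Theta$ be the sum of $\arg(x_j-x_k)$ over the pairs with $x_j\in P_l$, $x_k\in P_{l'}$ and $l<l'$. Then $\nabla_{x_j}\Theta$ is the contribution to $A_j$ of the squares not containing $x_j$. We multiply a product of almost optimal functions for the single squares by $\exp(-i\alpha\Theta)$. The result is symmetric in the particles of each square. We extend it by symmetry, then by zero, and normalize.
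\end{proof}

A {\it dyadic system} $\mathcal D$ consists of the squares of a grid, called {\it top squares}, and of all the squares obtained from them by repeated division into four {\it children}. We always discard the null set of configurations in which two particles coincide, or a particle lies on the boundary of a square of $\mathcal D$. For real $k\ge1$, we set
\[
\mathcal S_k(x):=\Big\{P\in\mathcal D\,:\,1\le n_P\le k,\mbox{ and $P$ is a top square or its parent $Q$ has }n_Q>k\Big\}.
\]
These squares are disjoint and cover the $N$ particles.

We call a family of symmetric functions $w_{P,n}:P^n\to[0,+\infty]$ {\it admissible} if
\[
\int_{P^n}w_{P,n}\,|\varphi|^2\,dx\le T(\varphi),\qquad\mbox{for every square $P$, every $n\ge1$ and every }\varphi\in H_\alpha(P^n).
\]
We write $w_P(x)$ for the value of $w_{P,n_P}$ at the particles lying in $P$.

\begin{lemma}[Covering lemma]\label{lm:cover}
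For every admissible family, every $k\ge1$ and every $\psi\in H_\alpha(\R^{2N})$, we have
\[
\Big\langle\sum_{P\in\mathcal S_k}w_P\Big\rangle\le T(\psi).
\]
In particular,
\begin{equation}\label{Fk}
\langle F_k\rangle\le T(\psi),\qquad\mbox{where }F_k:=\sum_{P\in\mathcal S_k}\frac{E_{n_P}}{|P|}.
\end{equation}
\end{lemma}
\begin{proof}
Let $P_j(x)$ be the square of $\mathcal S_k(x)$ containing $x_j$, and let $y\in P_1(x)\times\dots\times P_N(x)$. If $Q\in\mathcal D$ contains some $P_j(x)$, then every $P_l(x)$ is either contained in $Q$ or disjoint from it. Thus $n_Q(y)=n_Q(x)$. By applying this to $P_j(x)$ and to its parent, we get $P_j(y)=P_j(x)$ for every $j$.

Hence, up to a null set, $\R^{2N}$ is the disjoint union of countably many cells $P_1\times\dots\times P_N$, on each of which $\mathcal S_k$ is constant. Fix a cell and one of its squares $P$. The variables $x_j$ with $P_j=P$ range over the whole of $P^{n_P}$, while the others stay outside $P$. By Lemma \ref{lm:freeze} and Fubini's Theorem,
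\[
\int_{P_1\times\dots\times P_N}w_P\,|\psi|^2\,dx\le\sum_{j\,:\,P_j=P}\int_{P_1\times\dots\times P_N}|D_j\psi|^2\,dx .
\]
We sum over the distinct squares of the cell, and then over the cells.
\end{proof}

The last part of this proof also applies to a fixed grid. In particular, if $Q_0$ is divided into $m^2$ equal squares $P$, then for every $\psi\in H_\alpha(Q_0^n)$
\begin{equation}\label{brack}
m^2\,\Big\langle\sum_PE_{n_P}\Big\rangle\le T(\psi),\qquad\mbox{and thus}\qquad E_n\ge m^2\min_{n_1+\dots+n_{m^2}=n}\sum_lE_{n_l}.
\end{equation}

\section{A Poincar\'e inequality for few particles}\label{sec:3}

The next result plays the role of the Poincar\'e inequality for boundary disks of \cite{Ha,BB}. The bound on $E_2$ is known, see \cite{LL,LSe}.

\begin{prop}[Two particles]\label{prop:two}
We have $E_2\ge c_0\,\alpha$. Moreover, for every square $P$,
\begin{equation}\label{pair}
c_0\,\alpha^2\int_{P^2}\frac{|\psi|^2}{|x_1-x_2|^2}\,dx\le T(\psi),\qquad\mbox{for every }\psi\in H_\alpha(P^2).
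\end{equation}
\end{prop}
\begin{proof}
We can take $P=Q_0$. We write $x_1=X+r$ and $x_2=X-r$, and use polar coordinates $(\varrho,\theta)$ for $r$. Then
\[
2\left(|D_1\psi|^2+|D_2\psi|^2\right)=|\nabla_X\psi|^2+|\partial_\varrho\psi|^2+\frac{|(-i\,\partial_\theta+\alpha)\psi|^2}{\varrho^2}.
\]
{\bf Step 1: estimate on the circles.} If $\varrho<\mathrm{dist}(X,\partial Q_0)$, both particles stay in $Q_0$ for all $\theta$. By symmetry, $\psi$ is $\pi$-periodic in $\theta$. Since $|2q+\alpha|\ge\alpha$ for all $q\in\mathbb Z$, a Fourier expansion gives
\[
\alpha^2\int_0^{2\pi}|\psi|^2\,d\theta\le\int_0^{2\pi}|(-i\,\partial_\theta+\alpha)\psi|^2\,d\theta .
\]
By integrating over the circles, we get
\begin{equation}\label{circles}
\iint_{\{|r|<\mathrm{dist}(X,\partial Q_0)\}}\left(|\partial_\varrho\psi|^2+\frac{\alpha^2}{\varrho^2}\,|\psi|^2\right)dX\,dr\le C_0\,T(\psi).
\end{equation}

\noindent{\bf Step 2: the bound on $E_2$.} For $X\in Q_0/2$ and $\varrho<1/4$, set $h(\varrho)=\int_0^{2\pi}|\psi|^2\,d\theta$. By \eqref{circles}, for almost every $X$ the function $h(\varrho)/\varrho$ is integrable, so $\liminf_{\varrho\to0}h(\varrho)=0$. Young's inequality then gives
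\[
\alpha\,\sup h\le\alpha\int_0^{1/4}|h'|\,d\varrho\le\int_{\{|r|<1/4\}}\left(|\partial_\varrho\psi|^2+\frac{\alpha^2}{\varrho^2}\,|\psi|^2\right)dr .
\]
Hence $\alpha\int_\Gamma|\psi|^2\,dx\le C_0\,T(\psi)$ for $\Gamma=\{X\in Q_0/2,\ |r|<1/4\}$. By \eqref{wirt}, we get $E_2\ge c_0\,\alpha$.

\vskip.2cm\noindent{\bf Step 3: reaching the boundary.} Fix $r$ with $0<|r|<1/4$ and put $\lambda=1-2|r|$. The variable $X$ ranges over a rectangle $R_r\subset Q_0$ centered at the origin. For $X\in R_r$,
\[
|\psi(X,r)|^2\le2\,|\psi(\lambda X,r)|^2+(1-\lambda)\int_\lambda^1|\nabla_X\psi(\tau X,r)|^2\,d\tau .
\]
Since $\lambda>1/2$, it follows that
\[
\int_{R_r}\frac{|\psi|^2}{|r|^2}\,dX\le8\int_{\lambda Q_0}\frac{|\psi|^2}{|r|^2}\,dX+16\int_{R_r}|\nabla_X\psi|^2\,dX .
\]
On $\lambda Q_0$ we have $\mathrm{dist}(X,\partial Q_0)>|r|$. We integrate in $r$ and use \eqref{circles}. This bounds the part of the integral in \eqref{pair} where $|r|<1/4$. The remaining part is bounded by Step 2.
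\end{proof}

The first estimate below and its proof are due to Lundholm and Seiringer \cite{LSe}. We include the short argument.

\begin{coro}\label{coro:few}
We have
\begin{equation}\label{quad}
E_n\ge c_0\,\alpha\,n^2,\qquad\mbox{for every }n\ge2 .
\end{equation}
Moreover, for $n\in\{3,4\}$, every square $P$ and every $\psi\in H_\alpha(P^n)$,
\begin{equation}\label{triple}
c_0\,\alpha\sum_{j<k<l}\int_{P^n}\frac{|\psi|^2}{\mathrm{diam}\{x_j,x_k,x_l\}^2}\,dx\le T(\psi).
\end{equation}
\end{coro}
\begin{proof}
Let $\Gamma\subset Q_0^n$ be the set where $x_1,x_2$ lie in a given quarter of $Q_0$ and the other particles lie outside it. Lemma \ref{lm:freeze} gives $4E_2\int_\Gamma|\psi|^2\,dx\le T(\psi)$. By \eqref{wirt}, we get $E_n\ge c_n\,\alpha$, with $c_n>0$ depending on $n$ only.

Choose an absolute $c>0$ such that $E_n\ge c\,\alpha\,(n-1)$ for $n\le4$. We prove the same bound for $n\ge5$ by induction, using \eqref{brack} with $m=2$. Since $E_n>0$, the minimum there is not attained by putting all the particles in one square. Thus
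\[
E_n\ge4\,c\,\alpha\,(n-4)\ge c\,\alpha\,(n-1).
\]
Now \eqref{brack} with $m=\lfloor\sqrt{n/2}\rfloor$ gives $E_n\ge c\,\alpha\,m^2\,(n-m^2)\ge c\,\alpha\,n^2/16$.

For \eqref{triple}, we take $P=Q_0$ and extend $|\psi|$ to a function in $W^{1,2}(\R^{2n})$. The classical Hardy inequality in $\R^4$, in the variables $(x_k,x_l)$ and with pole $(x_j,x_j)$, bounds each integral by $C_0\,(\|\psi\|_{L^2}^2+T(\psi))$. We conclude by \eqref{quad}.
\end{proof}

\section{From Neumann to Dirichlet conditions}\label{sec:4}

\begin{lemma}\label{lm:sub}
For $1\le n\le N$ we have
\[
\ED_N\le8\pi^2N^2\qquad\mbox{and}\qquad\frac{\ED_N}{N^2}\le\frac{\ED_n}{n^2}+C_0\sqrt{\frac nN}.
\]
Consequently, $\ED_N/N^2$ converges to $\e(\alpha)\in[c_0\,\alpha,2\pi^2]$, and $\e(1)=2\pi$.
\end{lemma}
\begin{proof}
Write $N=q\,n+r$ with $0\le r<n$, and divide $Q_0$ into $m^2\ge q+1$ equal squares, where $m=\lfloor\sqrt{N/n}\rfloor+1$. Lemma \ref{lm:glue} gives $\ED_N\le m^2\,(q\,\ED_n+\ED_r)$. Since $\ED_1=2\pi^2$, the choice $n=1$ yields the first estimate. For general $n$ we then get
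\[
\frac{\ED_N}{N^2}\le\left(1+3\sqrt{\frac nN}\right)\left(\frac{\ED_n}{n^2}+8\pi^2\,\frac nN\right),
\]
which yields the second one. Thus $\ED_N/N^2$ converges to its infimum, which is at least $c_0\,\alpha$ by \eqref{quad}. For $\alpha=1$, the number $\ED_N$ is the sum of the first $N$ Dirichlet eigenvalues of $Q_0$. By Weyl's law the $j$-th one is asymptotic to $4\pi j$, so $\e(1)=2\pi$.
\end{proof}

\begin{prop}[Cutting along boundary circles]\label{prop:cut}
For every large $n$ there exist $\omega_0,\dots,\omega_n\ge0$ with sum $1$, such that
\[
\sum_{k=0}^n\omega_k\,\ED_k\le E_n+C\,n^{11/6}\qquad\mbox{and}\qquad\sum_{k=0}^n\omega_k\,(n-k)\le C\,n^{5/6}.
\]
\end{prop}
\begin{proof}
Take a normalized $\psi\in H_\alpha(Q_0^n)$ with $T(\psi)\le E_n+1\le C_0\,n^2$. Divide $Q_0$ into $m^2$ squares $P$ of side $\ell=1/m$, where $m=\lceil\sqrt n\rceil$. By \eqref{quad} we have $n_P^2\le1+C\,E_{n_P}$. Thus \eqref{brack} gives
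\begin{equation}\label{moment}
\sum_P\langle n_P^2\rangle\le m^2+C\,\ell^2\,T(\psi)\le C\,n .
\end{equation}

\noindent{\bf Step 1: choice of the disks.} For a vertex $z$ of the grid, let $\nu_z(x)$ be the number of particles in the disk $B_{3\ell}(z)$. Each disk meets a bounded number of squares, and conversely. So \eqref{moment} implies $\sum_z\langle(1+\nu_z)^2\rangle\le C\,n$.

Let $J=\lfloor n^{1/6}\rfloor$. Consider the $J$ squares concentric with $Q_0$ whose sides lie on the grid lines at distance $3\ell,4\ell,\dots,(J+2)\,\ell$ from $\partial Q_0$. Their boundaries are disjoint. Hence one of them, which we call $S$, satisfies
\begin{equation}\label{fence}
\sum_{z\in Z}\langle(1+\nu_z)^2\rangle\le\frac{C\,n}{J}\le C\,n^{5/6},
\end{equation}
where $Z$ is the set of vertices on $\partial S$. At most $4m\,(J+2)\le C_0\,n^{2/3}$ squares of the grid lie outside $S$. By \eqref{moment} and the Cauchy--Schwarz inequality,
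\begin{equation}\label{lost}
\langle n-n_S\rangle\le C\,n^{5/6}.
\end{equation}

\noindent{\bf Step 2: a partition of unity.} For $z\in Z$ and $\tau\in(\ell,2\ell)$, define
\[
a_z(\tau,x)=\min\Big\{\ell,\ \min_j\big||x_j-z|-\tau\big|\Big\},\qquad b_z(x)=\left(\int_\ell^{2\ell}a_z(\tau,x)^2\,d\tau\right)^{1/2},\qquad\chi_z=\frac{a_z}{b_z}.
\]
The function $a_z$ is symmetric and $1$-Lipschitz in $x\in\R^{2n}$. Only the $\nu_z$ particles in $B_{3\ell}(z)$ affect it. Thus $a_z\ge\ell/(4+4\nu_z)$ for a set of radii $\tau$ of measure at least $\ell/2$, and
\[
b_z^2\ge\frac{\ell^3}{32\,(1+\nu_z)^2}.
\]
In particular, $\chi_z$ is bounded and Lipschitz in $x$. With gradients taken in $x$, we have
\[
\int\chi_z^2\,d\tau=1,\qquad\int\chi_z\nabla\chi_z\,d\tau=0,\qquad\nabla a_z=b_z\nabla\chi_z+\chi_z\nabla b_z .
\]
The last two terms are orthogonal in $L^2(d\tau)$. Therefore
\[
\int|\nabla\chi_z|^2\,d\tau\le\frac1{b_z^2}\int|\nabla a_z|^2\,d\tau\le\frac{32\,(1+\nu_z)^2}{\ell^2}.
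\]
For $t=(t_z)\in(\ell,2\ell)^Z$, we set $\chi^t(x)=\prod_{z\in Z}\chi_z(t_z,x)$. Then
\[
\int(\chi^t)^2\,dt=1,\qquad\int\chi^t\,\nabla\chi^t\,dt=0,\qquad\int|\nabla\chi^t|^2\,dt=\sum_{z\in Z}\int|\nabla\chi_z|^2\,d\tau ,
\]
since the mixed terms in the last integral vanish. By expanding $|D_j(\chi^t\psi)|^2$ and using \eqref{fence}, we obtain
\begin{equation}\label{ims}
\int T(\chi^t\psi)\,dt=T(\psi)+\Big\langle\int|\nabla\chi^t|^2\,dt\Big\rangle\le E_n+C\,n^{11/6}.
\end{equation}

\noindent{\bf Step 3: removing the outer particles.} Consider the open set
\[
G_t=S\cup\bigcup_{z\in Z}B_{t_z}(z)\subset Q_0 .
\]
The disks cover $\partial S$, so $\partial G_t$ is contained in the union of the circles $\partial B_{t_z}(z)$. Hence $\chi^t$ vanishes whenever a particle lies on $\partial G_t$.

The set $G_t$ is simply connected. Indeed, the nearest point projection $\Pi$ onto $\overline S$ is $1$-Lipschitz and fixes every $z\in Z$. Thus it maps each disk into itself, and the segments $[y,\Pi(y)]$ give a deformation retraction of $G_t$ onto $\overline S$.

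We split $Q_0^n$ according to which particles lie in $G_t$, and apply Lemma \ref{lm:freeze} to $(\chi^t-\varepsilon)_+\,\psi$. If $k$ particles lie in $G_t$, the resulting function $\varphi$ has compact support in $G_t^k$. Its extension by zero therefore satisfies $T(\varphi)\ge\ED_k\,\|\varphi\|_{L^2}^2$. We integrate over the outer particles, drop their kinetic energy and let $\varepsilon\to0$. This gives
\[
T(\chi^t\psi)\ge\big\langle\ED_{n_{G_t}}\,(\chi^t)^2\big\rangle .
\]
Finally, we set $\omega_k=\int\langle1_{\{n_{G_t}=k\}}\,(\chi^t)^2\rangle\,dt$. The first claimed estimate follows from \eqref{ims}. The second one follows from \eqref{lost}, because $n_{G_t}\ge n_S$.
\end{proof}

\begin{prop}\label{prop:gas}
The estimate \eqref{gas} holds. Moreover, for every large integer $\nu$ there exists $k$ such that
\begin{equation}\label{good}
\frac\nu2\le k\le2\,\nu\qquad\mbox{and}\qquad\frac{\ED_k}{k^2}\le\e+C\,\nu^{-1/6}.
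\end{equation}
\end{prop}
\begin{proof}
It is enough to prove \eqref{gas} for large $N$. By the definition of $\e$,
\[
\ED_k\ge\e\,k^2\ge\e\,N^2-2\,\e\,N\,(N-k).
\]
Thus the first inequality in \eqref{gas} follows from Proposition \ref{prop:cut}. The second one is obvious.

We turn to \eqref{good}. By \eqref{quad}, the function $k\mapsto E_k-2\,\e\,\nu\,k$ attains its minimum at some integer $n\ge0$. By \eqref{brack}, for every $m$
\[
\ED_{m^2\nu}\ge E_{m^2\nu}\ge m^4\left(E_n-2\,\e\,\nu\,n+2\,\e\,\nu^2\right).
\]
We divide by $m^4$ and let $m\to\infty$. Lemma \ref{lm:sub} gives
\[
E_n-2\,\e\,\nu\,n+\e\,\nu^2\le0 .
\]
This forces $n\ge\nu/2$ and, by \eqref{quad}, also $n\le C\,\nu$. Proposition \ref{prop:cut} now yields
\[
\sum_k\omega_k\left[\big(\ED_k-\e\,k^2\big)+\e\,(k-\nu)^2\right]=\sum_k\omega_k\left[\ED_k-2\,\e\,\nu\,k+\e\,\nu^2\right]\le C\,\nu^{11/6}.
\]
For some $k$, the bracket on the left is at most $C\,\nu^{11/6}$. Both of its terms are non-negative, so \eqref{good} follows.

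The last inequality in \eqref{gas} follows from Lemma \ref{lm:sub}, applied with $n$ equal to the integer $k$ given by \eqref{good} for $\nu=\lfloor N^{3/4}\rfloor$.
\end{proof}

\section{Proof of Theorem \ref{teo:hardy}}\label{sec:5}

The assertions on $\e$ are contained in Lemma \ref{lm:sub}. We fix $\psi\in H_\alpha(\R^{2N})$ and a dyadic system $\mathcal D$. The first three steps show that
\begin{equation}\label{dyadic}
\langle V_{\mathcal D}\rangle\le\left(\frac{\log N}{\e\,\log4}+C\right)T(\psi),\qquad\mbox{where }V_{\mathcal D}:=\sum_{Q\in\mathcal D}\frac{n_Q\,(n_Q-1)}{|Q|}.
\end{equation}
For each configuration, only finitely many squares have $n_Q\ge2$.

\vskip.2cm\noindent{\bf Step 1: squares with at most four particles.} The squares of $\mathcal D$ containing a given set of diameter $\delta$ are nested and have area at least $\delta^2/2$. So the sum of their inverse areas is at most $3/\delta^2$.

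A square with $n_Q=2$ is contained in a square of $\mathcal S_2$ holding the same two particles. A square with $n_Q\in\{3,4\}$ is contained in a square of $\mathcal S_4$, and contains three of its particles. We apply Lemma \ref{lm:cover} twice: with $k=2$ and the weights in \eqref{pair}, then with $k=4$ and the weights in \eqref{triple}. For the other particle numbers we take zero weights. This gives
\begin{equation}\label{light}
\Big\langle\sum_{2\le n_Q\le4}\frac{1}{|Q|}\Big\rangle\le\frac{C_0}{\alpha^2}\,T(\psi).
\end{equation}

\noindent{\bf Step 2: squares with more than $k$ particles.} Let $k\ge4$. Every square with $n_Q>k$ contains a minimal one with this property. By summing a geometric series over the ancestors of each minimal square, we get
\[
\sum_{n_Q>k}\frac1{|Q|}\le\frac43\sum_{Q\text{ minimal}}\frac1{|Q|}.
\]
A minimal square has a child $P$ with $k/4<n_P\le k$. This child belongs to $\mathcal S_k$ and contains at least two particles, so $E_{n_P}\ge c_0\,\alpha\,k^2$ by \eqref{quad}. From \eqref{Fk} we infer
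\begin{equation}\label{crowded}
\Big\langle\sum_{n_Q>k}\frac1{|Q|}\Big\rangle\le\frac{C_0}{\alpha\,k^2}\,T(\psi).
\end{equation}
By grouping the squares with $2^m<n_Q\le2^{m+1}$, we obtain
\begin{equation}\label{rem}
\langle\mathcal R\rangle\le C\sum_{m\ge2}2^{-m/6}\,T(\psi)\le C\,T(\psi),\qquad\mbox{where }\mathcal R:=\sum_{n_Q\ge5}\frac{n_Q^{11/6}}{|Q|}.
\end{equation}

\noindent{\bf Step 3: the leading term.} Let $p_1,\dots,p_4\ge0$ have sum $1$, and put $\sigma=4\sum_jp_j^2\ge1$. We claim that
\begin{equation}\label{entropy}
1\le\frac{1}{\log4}\sum_{j=1}^44\,p_j^2\,\log\frac1{p_j}+3\,(\sigma-1),
\end{equation}
where terms with $p_j=0$ are omitted. Indeed, the numbers $s_j=4p_j-1$ satisfy $s_j\le3$, $\sum s_j=0$ and $\sum s_j^2=4\,(\sigma-1)$. Since $\log(4p_j)\le s_j$,
\[
\sum_j4\,p_j^2\,\log(4p_j)\le\frac14\sum_j(1+s_j)^2\,s_j=\frac14\sum_j(2+s_j)\,s_j^2\le5\,(\sigma-1).
\]
Thus the first term on the right-hand side of \eqref{entropy} is at least $\sigma-5\,(\sigma-1)/\log4$. As $5/\log4<4$, the claim follows.

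Set $f(Q)=n_Q^2/|Q|$. For a square $Q$ with $n_Q\ge5$ and children $Q_1,\dots,Q_4$, we apply \eqref{entropy} with $p_j=n_{Q_j}/n_Q$. Since $f(Q_j)=4\,p_j^2\,f(Q)$, we get
\begin{equation}\label{onestep}
f(Q)\le\frac1{\log4}\sum_jf(Q_j)\,\log\frac{n_Q}{n_{Q_j}}+3\,\Big(\sum_jf(Q_j)-f(Q)\Big).
\end{equation}
We sum over all such $Q$. The last terms telescope. The only positive contributions left come from children with at most four particles, and for these $f(Q_j)\le64/|Q|$. So the last terms add up to at most $C_0\,\mathcal R$.

In the other terms we use the first inequality in \eqref{gas}, in the form $n^2\le E_n/\e+C\,n^{11/6}$. Since $p^{11/6}\log(1/p)\le1$ on $(0,1]$, the errors add up to at most $C\,\mathcal R$. Hence
\[
\sum_{n_Q\ge5}f(Q)\le\frac1{\e\,\log4}\sum_{n_Q\ge5}\sum_j\frac{E_{n_{Q_j}}}{|Q_j|}\int_{n_{Q_j}}^{n_Q}\frac{dk}k+C\,\mathcal R,
\]
where empty children are omitted. A non-empty child $Q_j$ belongs to $\mathcal S_k$ exactly when $n_{Q_j}\le k<n_Q$. By exchanging sum and integral, we arrive at
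\[
\sum_{n_Q\ge5}f(Q)\le\frac1{\e\,\log4}\int_1^NF_k\,\frac{dk}k+C\,\mathcal R .
\]
Together with \eqref{Fk}, \eqref{light} and \eqref{rem}, this proves \eqref{dyadic}.

\vskip.2cm\noindent{\bf Step 4: back to $W$.} We average \eqref{dyadic} over all rotations and translations of a dyadic system with top squares of side $L$. With the notation of Appendix \ref{app}, the mean of $V_{\mathcal D}$ is $\sum_{j\ge0}M_{2^{-j}L}$. We then integrate with respect to $dL/L$ over $(L_0,2L_0)$. This gives
\[
\Big\langle\int_0^{2L_0}M_\ell\,\frac{d\ell}\ell\Big\rangle\le\left(\frac{\log N}{2\,\e}+C\right)T(\psi).
\]
We let $L_0\to\infty$ and use \eqref{average}. The result is
\[
\frac1{\kappa_N(\alpha)}\le\frac{\pi}{2\,\e}\,\log N+C .
\]

\noindent{\bf Step 5: sharpness.} We test the Hardy inequality with the competitors for $\ED_N$, extended by zero. By \eqref{riesz} and \eqref{gas}, for large $N$
\[
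\frac1{\kappa_N(\alpha)}\ge\frac{\pi\,N^2\,(\log N-13)}{2\,\ED_N}\ge\frac{\pi\,(\log N-13)}{2\,(\e+C\,N^{-1/8})}\ge\frac{\pi}{2\,\e}\,\log N-C .
\]
For the remaining values of $N$ it is enough to enlarge $C$. \qed

\section{Proof of Theorem \ref{teo:gas}}\label{sec:6}

By Proposition \ref{prop:gas}, only the continuity remains to be proved. Fix $\alpha_0>0$ and recall that all our constants are uniform for $\alpha\in[\alpha_0,1]$. Let $\alpha,\beta\in[\alpha_0,1]$, with $h=|\alpha-\beta|$ small and positive. Let $k$ be given by \eqref{good} for the parameter $\alpha$ and for $\nu=\lfloor h^{-3/2}\rfloor$.

For $k$ particles, the Cauchy--Schwarz inequality gives $\sum_j|A_j|^2\le2\,k\,W$. Thus, if $\psi\in H_\alpha(Q_0^k)$ has compact support, Theorem \ref{teo:hardy} yields
\[
T_\beta(\psi)^{1/2}\le T_\alpha(\psi)^{1/2}+h\,\langle2\,k\,W\rangle^{1/2}\le\left(1+C\,h\,\sqrt{k\log k}\right)T_\alpha(\psi)^{1/2}.
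\]
In particular, $\psi\in H_\beta(Q_0^k)$. We take the infimum over normalized $\psi$ and divide by $k^2$. By the definition of $\e(\beta)$ and by \eqref{good},
\[
\e(\beta)\le\left(1+C\,h^{1/4}\,|\log h|^{1/2}\right)^2\left(\e(\alpha)+C\,h^{1/4}\right).
\]
The roles of $\alpha$ and $\beta$ can be exchanged. Hence $|\e(\alpha)-\e(\beta)|\le C\,h^{1/4}\,|\log h|^{1/2}$, which concludes the proof. \qed

\section{Some consequences}\label{sec:7}

We first describe how the Hardy constant degenerates near the bosonic statistics.

\begin{coro}
For every $0<\alpha\le1$ and $N\ge2$, we have
\[
\kappa_N(\alpha)\ge\frac{c_0\,\alpha^2}{1+\alpha\,\log N}.
\]
\end{coro}
\begin{proof}
By using \eqref{crowded} for $k=2^m$ with $4\le2^m<N$, we get
\[
\Big\langle\sum_{n_Q\ge5}\frac{n_Q^2}{|Q|}\Big\rangle\le\frac{C_0\,\log N}{\alpha}\,T(\psi).
\]
We combine this with \eqref{light} and average as in Step 4 of Section \ref{sec:5}.
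\end{proof}

\begin{oss}
Both powers of $\alpha$ are optimal. Separation of variables gives $\kappa_2(\alpha)=2\,\alpha^2$, while Theorem \ref{teo:hardy} and \eqref{LS} give $\lim_{N\to\infty}\kappa_N(\alpha)\log N\le C_0\,\alpha$.
\end{oss}

Theorem \ref{teo:gas} also gives the ground state energy of trapped anyons, for every fixed $\alpha$.

\begin{coro}[Thomas--Fermi limit]
Let $0<\alpha\le1$ and let $U:\R^2\to[0,+\infty)$ be continuous, with $U(z)\to+\infty$ as $|z|\to\infty$. Let $\mathcal E_N$ be the infimum of $T_\alpha(\psi)+N\,\langle\sum_jU(x_j)\rangle$ over normalized $\psi\in H_\alpha(\R^{2N})$. Then
\[
\lim_{N\to\infty}\frac{\mathcal E_N}{N^2}=\min\left\{\int_{\R^2}\big(\e(\alpha)\,\rho^2+U\rho\big)\,dz\,:\,\rho\ge0,\ \int_{\R^2}\rho\,dz=1\right\}.
\]
In particular, the ground state energy of $\sum_j(D_j^2+|x_j|^2)$ is asymptotic to $\frac43\sqrt{\e(\alpha)/\pi}\;N^{3/2}$.
\end{coro}
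\begin{proof}
The minimizer is $\rho=(\mu-U)_+/(2\,\e)$, where $\mu$ is fixed by the constraint. The minimum equals $\mu-\int(\mu-U)_+^2\,dz/(4\,\e)$. Consider a grid of squares $P$ of side $\ell$.

We apply Lemma \ref{lm:glue} to the finitely many squares meeting the support of $\rho$, with $N\int_P\rho\,dz+O(1)$ particles in $P$. By \eqref{gas},
\[
\limsup_{N\to\infty}\frac{\mathcal E_N}{N^2}\le\sum_P\left[\frac{\e}{\ell^2}\Big(\int_P\rho\,dz\Big)^2+\sup_PU\int_P\rho\,dz\right].
\]
Conversely, by arguing as for \eqref{brack}, we have
\[
\mathcal E_N\ge\mu\,N^2+\inf_{\sum n_P=N}\ \sum_P\left[\frac{E_{n_P}}{\ell^2}-N\,n_P\,\big(\mu-\inf_PU\big)\right].
\]
Only the finitely many squares with $\inf_PU<\mu$ can contribute negatively. For these we use \eqref{gas} and minimize over $n_P$. This gives
\[
\liminf_{N\to\infty}\frac{\mathcal E_N}{N^2}\ge\mu-\frac{\ell^2}{4\,\e}\sum_P\big(\mu-\inf_PU\big)_+^2 .
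\]
We let $\ell\to0$ in both estimates. For $U(z)=|z|^2$ we have $\mu=2\sqrt{\e/\pi}$, and the minimum is $2\mu/3$. By scaling, the energy in the last assertion equals $N^{-1/2}\,\mathcal E_N$.
\end{proof}

\appendix

\section{An averaging formula}\label{app}

For $\ell>0$ and a configuration $x$ of distinct points, let $M_\ell(x)$ be the mean of
\[
\sum_Q\frac{n_Q\,(n_Q-1)}{\ell^2},
\]
where $Q$ runs over a uniformly rotated and translated grid of side $\ell$. The leading term in \eqref{riesz} below is well known in the theory of Riesz energies, see \cite{HS}.

\begin{prop}
We have
\begin{equation}\label{average}
W(x)=\pi\int_0^\infty M_\ell(x)\,\frac{d\ell}\ell .
\end{equation}
Moreover,
\begin{equation}\label{riesz}
W(x)\ge\frac\pi2\,N^2\,(\log N-13),\qquad\mbox{for every }x\in Q_0^N .
\end{equation}
\end{prop}
\begin{proof}
Let $g(a,b)=(1-|a|)_+(1-|b|)_+$, so that $\int_{\R^2}g=1$. Let $\overline g(\varrho)$ be the mean of $g$ on the circle of radius $\varrho$ centered at the origin. Two points at distance $\delta$ lie in the same square of the grid with probability $\overline g(\delta/\ell)$, and
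\[
\int_0^\infty\frac{\overline g(\delta/\ell)}{\ell^2}\,\frac{d\ell}\ell=\frac1{\delta^2}\int_0^\infty\overline g(\varrho)\,\varrho\,d\varrho=\frac1{2\pi\,\delta^2}.
\]
By summing over ordered pairs of particles, we get \eqref{average}.

At most $(1+3\ell)^2/\ell^2$ squares of a grid of side $\ell$ meet $Q_0$. For $x\in Q_0^N$, the Cauchy--Schwarz inequality thus gives
\[
M_\ell(x)\ge\frac{N^2}{(1+3\ell)^2}-\frac N{\ell^2}\ge N^2\,(1-6\ell)-\frac N{\ell^2}.
\]
We use this in \eqref{average} for $N^{-1/2}<\ell<1$, and $M_\ell\ge0$ elsewhere. This proves \eqref{riesz}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} F. Bianchi, L. Brasco, The fractional Makai-Hayman inequality, Ann. Mat. Pura Appl. (4), {\bf 201} (2022).

\bibitem{DL} F. J. Dyson, A. Lenard, Stability of matter. I, J. Math. Phys., {\bf 8} (1967).

\bibitem{Fe} C. Fefferman, The uncertainty principle, Bull. Amer. Math. Soc. (N.S.), {\bf 9} (1983).

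\bibitem{FL} C. Fefferman, R. de la Llave, Relativistic stability of matter. I, Rev. Mat. Iberoamericana, {\bf 2} (1986).

\bibitem{FHLS} R. L. Frank, T. Hoffmann-Ostenhof, A. Laptev, J. P. Solovej, Hardy inequalities for large fermionic systems, J. Spectr. Theory, {\bf 14} (2024).

\bibitem{GS} G. M. Graf, D. Schenker, On the molecular limit of Coulomb gases, Comm. Math. Phys., {\bf 174} (1995).

\bibitem{HS} D. P. Hardin, E. B. Saff, Minimal Riesz energy point configurations for rectifiable $d$-dimensional manifolds, Adv. Math., {\bf 193} (2005).

\bibitem{Ha} W. K. Hayman, Some bounds for principal frequency, Applicable Anal., {\bf 7} (1977/78).

\bibitem{HHLT} M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, A. Laptev, J. Tidblom, Many-particle Hardy inequalities, J. Lond. Math. Soc. (2), {\bf 77} (2008).

\bibitem{LW} A. Laptev, T. Weidl, Hardy inequalities for magnetic Dirichlet forms, Oper. Theory Adv. Appl., {\bf 108} (1999).

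\bibitem{LL} S. Larson, D. Lundholm, Exclusion bounds for extended anyons, Arch. Ration. Mech. Anal., {\bf 227} (2018).

\bibitem{LNP} D. Lundholm, P. T. Nam, F. Portmann, Fractional Hardy--Lieb--Thirring and related inequalities for interacting systems, Arch. Ration. Mech. Anal., {\bf 219} (2016).

\bibitem{LSe} D. Lundholm, R. Seiringer, Fermionic behavior of ideal anyons, Lett. Math. Phys., {\bf 108} (2018).

\bibitem{LSo} D. Lundholm, J. P. Solovej, Hardy and Lieb--Thirring inequalities for anyons, Comm. Math. Phys., {\bf 322} (2013).

\end{thebibliography}

\end{document}
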